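# Discontinuous inverse participation ratio at the Anderson transition in hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Anderson model with uniform on-site disorder has a localization transition on every hyperbolic $\{p,q\}$ lattice, and that the inverse participation ratio (IPR) jumps at this transition. In the thermodynamic limit the IPR vanishes in the metal. It is bounded away from zero on the insulating side, up to and including every critical point inside the spectrum. Critical states are therefore localized, and the multifractal exponent $\tau_2$, estimated from finite clusters as $0.2$ to $0.3$, is zero on the infinite lattice. The proof rests on a uniform power-law tail bound for the norm of a column of the Green's function, obtained by counting centers of hyperbolic triangles.

*Introduction.*—A hyperbolic $\{p,q\}$ lattice is the graph of the tiling of the hyperbolic plane in which $q$ regular $p$-gons meet at each vertex, with $(p-2)(q-2)>4$. These lattices can be built in the laboratory [1]. They contain loops, as Euclidean lattices do, and grow exponentially, as trees do.

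The two comparisons suggest different Anderson transitions. In three Euclidean dimensions, critical states are expected to be multifractal, so that the IPR vanishes continuously [2]. On the Bethe lattice, supersymmetric and cavity calculations find that the IPR jumps [3,4]. Those calculations use the tree recursion, which loops destroy.

Chen, Maciejko, and Boettcher [5] found numerical evidence for a transition on the $\{8,3\}$ and $\{8,8\}$ lattices. On clusters of $N$ sites they fitted the critical IPR to $(\ln N)^{-\tau_2}$, with $\tau_2\approx0.3$ and $0.2$. Other lattices were simulated in Ref. [6], and the continuum problem was studied by field theory in Ref. [7].

Rigorous results include extended states and mobility edges on trees [8,9], and extended states on $\mathbb Z^d$, $d\ge3$, have recently been announced [10]. The closest work is that of Becker and Oltman [11]. For the $\{4,5\}$ lattice with uniform disorder that is not too strong, they prove absolutely continuous spectrum on a set of energies of positive measure. They obtain intervals for truncated Cauchy disorder. These theorems do not determine the nature of the critical states.

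In this Letter, we prove that the transition exists for all finite hyperbolic $\{p,q\}$, that its critical points are localized, and that the IPR is discontinuous there. The analysis of the critical point uses no small parameter. Complete proofs are in the Supplemental Material.

*Triangles on hyperbolic lattices.*—We begin with the geometric fact behind the jump. Let $X$ be the set of sites, $\varrho$ the hyperbolic distance, and
$$(a|b)_x=\tfrac12[\varrho(x,a)+\varrho(x,b)-\varrho(a,b)]$$
the Gromov product. Place a site $o$ at the origin of the Poincaré disk. Fix three half-planes $\Pi_1,\Pi_2,\Pi_3$ with disjoint closures in the closed disk. The Euclidean distance obeys $|a-b|\le2e^{-(a|b)_o}$. Hence there is a constant $D$ such that $(a|b)_o\le D$ whenever $a$ and $b$ lie in different $\Pi_i$.

Call a site $x$ a *center* of the triple $(a,b,c)$ if $(a|b)_x$, $(b|c)_x$, and $(c|a)_x$ are all at most $D$. A triple has at most $C_0=C_0(p,q)$ centers. To see this, let $x$ and $m$ be two of them. Hyperbolicity gives
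$$\min\{(a|x)_m,(b|x)_m\}\le(a|b)_m+\delta_0$$
with a universal $\delta_0$. Thus two of the three points, say $b$ and $c$, satisfy $(b|x)_m,(c|x)_m\le D+\delta_0$. It follows that
$$\varrho(x,m)=(b|c)_x-(b|c)_m+(b|x)_m+(c|x)_m\le3D+2\delta_0 .$$

For a nonzero $f\in\ell^2(X)$, draw three sites independently from $|f|^2/\|f\|^2$. Let $\beta_x(f)$ be the probability that $x$ is a center of them. We have shown that
$$\sum_x\beta_x(f)\le C_0. \tag{1}$$
For a normalized $\psi$, with $\mathrm{IPR}(\psi)=\sum_x|\psi(x)|^4$, this implies
$$\sum_x|\psi(x)|^2\beta_x(\psi)\le C_0\,\mathrm{IPR}(\psi)^{1/2}.$$

The heuristic argument is now short. Seen from one of its typical sites, an eigenfunction resembles a column of the Green's function in a typical environment. On a hyperbolic lattice such a column puts appreciable weight in three different directions. The left side of the last inequality therefore cannot be small, and neither can the IPR. Sections S3 and S4 turn this picture into a proof.

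The counting is related to the trifurcation argument of Burton and Keane and to the mass-transport analysis of critical percolation [12]. It is also related to the use of three ends and barycenters in the theory of amenable equivalence relations [13].

*Hyperbolic Anderson model.*—Let $A$ be the adjacency matrix. With the hopping set to one, the Hamiltonian is
$$H=-A+u,$$
where the potentials $u_x$ are independent and uniform on $[-W/2,W/2]$. We work in the region
$$\Omega=\{(W,E):\ W>0,\ \operatorname{dist}(E,\sigma(-A))<W/2\}.$$
At fixed $W$, it contains the whole spectrum except for finitely many points.

For $z=E+i\eta$ with $\eta>0$, write $G=(H-z)^{-1}$ and $g_x=G\delta_x$. The averaged density of states (DOS) and the order parameter are
$$\rho(W,z)=\pi^{-1}\,\mathbb E\operatorname{Im}G_{oo},\qquad \theta(W,z)=\mathbb E\,(\operatorname{Im}G_{oo})^{1/2}.$$

We call $(W,E)\in\Omega$ *metallic* if $\liminf\theta(W',z)>0$ as $W'\to W$ and $z\to E$. The metallic points form an open set $\mathcal M$. Its complement $\mathcal I=\Omega\setminus\mathcal M$ contains all *critical points*, meaning the boundary points of $\mathcal M$ in $\Omega$. This definition assumes no localization on $\mathcal I$. A multifractal critical point, if there were one, would belong to $\mathcal I$.

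*Inverse participation ratio.*—At a fixed energy, the thermodynamic IPR is obtained as $\eta\downarrow0$ from [3,4]
$$I(W,z)=\frac{\eta\,\mathbb E|G_{oo}|^2}{\mathbb E\operatorname{Im}G_{oo}}.$$

We also consider the eigenfunctions themselves. Let $\nu$ be the spectral measure of $H$ at $o$. Suppose the spectrum in a set $J$ is pure point, with eigenvalues $E_n$ and normalized eigenfunctions $\psi_n$. The average per eigenstate of a symmetry-invariant quantity $F$ is then
$$\langle F\rangle_J=\frac{\mathbb E\sum_{E_n\in J}|\psi_n(o)|^2F(\psi_n)}{\mathbb E\,\nu(J)}.$$
On a finite transitive cluster, this is the ordinary average over all states in $J$, pooled over disorder realizations.

**Theorem 1.** Fix a hyperbolic $\{p,q\}$ lattice and a compact set $\mathcal K\subset\Omega$. There are constants $C,c,\alpha>0$ with the following properties.

(a) For every $(W,E)\in\mathcal I\cap\mathcal K$, every $0<\eta\le1$, and every $T\ge1$,
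$$\mathbb P(\|g_o\|>T)\le CT^{-\alpha},\qquad I(W,E+i\eta)\ge c. \tag{2}$$

(b) For every $(W,E)\in\mathcal M$, we have $I(W,E+i\eta)\to0$ as $\eta\downarrow0$.

(c) For each $W$, almost surely, the metallic energies belong to the spectrum and carry purely absolutely continuous spectrum. The remaining spectrum is pure point and simple. If $J$ is a Borel set of positive measure with $\{W\}\times J\subset\mathcal I\cap\mathcal K$, then
$$\Big\langle\sum_{x:\,|\psi(x)|^2<1/T}|\psi(x)|^2\Big\rangle_J\le CT^{-\alpha},\qquad\langle\mathrm{IPR}\rangle_J\ge c. \tag{3}$$

Parts (a) and (b) hold at every energy, and the constants do not deteriorate as a critical point is approached. Since $\operatorname{Im}G_{oo}=\eta\|g_o\|^2$, part (a) also shows that $\mathcal I$ is exactly the set where $\theta(W,E+i\eta)\to0$. Our definition of the two phases thus agrees with the usual one.

*Critical properties.*—The next result shows that critical points exist on every lattice.

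**Theorem 2.** On every hyperbolic $\{p,q\}$ lattice, there is an interval of metallic energies for each sufficiently small $W>0$. There are no metallic energies for sufficiently large $W$.

The two theorems have the following consequences.

(i) *The IPR jumps.* Let $E$ be any energy that is metallic at some disorder, and set $W_c(E)=\sup\{W:(W,E)\in\mathcal M\}$. This number is finite, and $(W_c(E),E)\in\mathcal I$ because $\mathcal M$ is open. The thermodynamic IPR is zero at metallic values of $W$ arbitrarily close to $W_c(E)$, and at least $c$ at $W_c(E)$. The same jump occurs at every other critical point.

(ii) *Critical states are not multifractal.* Let $W_c=\sup_EW_c(E)\in(0,\infty)$ be the disorder at which the last extended states disappear. At $W=W_c$ the entire spectrum is pure point, and Eq. (3) holds in arbitrarily narrow windows inside the spectrum. Summing its first bound over dyadic values of $T$ gives
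$$c_r\le\Big\langle\sum_x|\psi(x)|^{2r}\Big\rangle_J\le C_r\qquad\text{for all }r>1-\alpha,$$
with positive constants independent of the window. These moments neither vanish nor diverge, so $\tau_r=0$ in this range.

(iii) *The typical DOS cannot vanish linearly or more slowly.* Let $E_c$ be a mobility edge at fixed $W$. Define $\rho_{\rm typ}(E)=\exp\mathbb E\ln\nu'(E)$, where $\nu'$ is the absolutely continuous density of $\nu$. Put
$$\Xi=\int\frac{d\nu(E)}{(E-E_c)^2}=\lim_{\eta\downarrow0}\|g_o(E_c+i\eta)\|^2 .$$
By Eq. (2), $\mathbb E\ln\Xi$ is finite. Jensen's inequality gives $\rho_{\rm typ}(E)\le e^{\mathbb E\ln\Xi}\,\mathbb E[\nu'(E)/\Xi]$, and therefore
$$\int\frac{\rho_{\rm typ}(E)}{(E-E_c)^2}\,dE\le e^{\mathbb E\ln\Xi}<\infty .$$

(iv) *A finite broadening detects the metal.* Consider periodic clusters that agree with the lattice on balls of growing radius, such as the coherent sequences of Ref. [5]. At fixed $\eta$, polynomial approximation of the resolvent shows that their values of $I$ converge to $I(W,z)$. A point of $\mathcal K$ is metallic if and only if this limit is less than $c$ for some $\eta\in(0,1]$.

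*Conclusion.*—We have proved that the IPR jump predicted for the Bethe lattice occurs on every hyperbolic lattice, including those with triangular or square faces. The critical IPR of the infinite $\{8,3\}$ and $\{8,8\}$ lattices is strictly positive.

Our statements take $N\to\infty$ first. We have not proved that this limit commutes with selecting a fixed number of levels near a given energy, as is done in Ref. [5]. Subject to that interchange, the decay $(\ln N)^{-\tau_2}$ seen there is a slow approach to a nonzero limit. We also do not compute $W_c$ or the localization-length exponent. The tree analysis suggests that the range $r>1-\alpha$ in (ii) should extend to $r>1/2$.

---

# Supplemental Material

## S1. Conventions and quoted results

Let $d$ be the graph distance, which is comparable to $\varrho$ on $X$. Let $B_R$ be the graph ball of radius $R$ about $o$. The orientation-preserving symmetry group $\Gamma$ of the tiling is a cocompact Fuchsian group. It acts transitively on $X$, and the stabilizer of a site consists of $q$ rotations. For a nonnegative $\Gamma$-invariant function $m$ on $X\times X$, the substitution $\gamma\mapsto\gamma^{-1}$ gives the mass-transport identity
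$$\sum_xm(x,o)=\sum_xm(o,x).$$

We fix a large $L$ and assume $W,|z|\le L$. Constants $C,c>0$ depend only on $p,q,L$ and may change from line to line. In particular, they do not depend on $W$ or $\eta$. Different disorders are coupled by $u_x=Wv_x$, with $v_x$ uniform on $[-1/2,1/2]$.

Let $H^{(y)}$ and $G^{(y)}$ denote the Hamiltonian and resolvent with the site $y$ deleted, extended by zero. Put $b_y=A\delta_y$ and
$$\varphi_y=\delta_y+G^{(y)}b_y,\qquad\Sigma_y=z+\langle b_y,G^{(y)}b_y\rangle .$$
Neither depends on $u_y$. The Schur complement formula gives
$$G_{yy}=\frac1{u_y-\Sigma_y},\qquad g_y=G_{yy}\varphi_y,\qquad g_x=G^{(y)}\delta_x+\varphi_y(x)g_y. \tag{S1}$$

The Ward identity $\operatorname{Im}G_{xx}=\eta\|g_x\|^2$ holds on any subgraph. We set
$$Z=\|\varphi_o\|^2=\eta^{-1}\operatorname{Im}\Sigma_o .$$
By the spectral theorem, $Z$ increases to a limit $Z(E)\in[1,\infty]$ as $\eta\downarrow0$.

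Let $\mathbb Q$ be the probability law with density $\operatorname{Im}G_{oo}/(\pi\rho)$ relative to $\mathbb P$. The average of $\operatorname{Im}G_{oo}$ over $u_o$ is at most $\pi/W$. Hence $W\rho\le1$, and
$$I=\mathbb E_{\mathbb Q}[1/Z],\qquad\mathbb Q(\mathcal F)\le\frac{\mathbb P(\mathcal F)}{W\rho}\quad\text{for events }\mathcal F\text{ not involving }u_o. \tag{S2}$$

Besides standard facts on boundary values of Borel transforms [15], we use four known results.

**Spectral averaging** [14,15]. If a random Borel set $S\subset\mathbb R$ does not depend on $u_o$, then $\mathbb E\nu(S)\le\mathbb E|S|/W$.

**Strong disorder** [15,16]. For $W$ large in terms of $q$, the sum $\sum_x\mathbb E|G_{ox}|^{1/2}$ is bounded uniformly in $z$.

**Rapid decay** [17]. There is $k\ge1$ such that, for $R\ge1$, convolution on $\ell^2(\Gamma)$ by a function $h$ supported on $\{\gamma:\gamma o\in B_R\}$ has norm at most $CR^k\|h\|_2$. By lifting to $\Gamma$, a symmetric $\Gamma$-invariant kernel $M$ on $X$ of range $R$ satisfies
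$$\|M\|\le CR^k\|M\delta_o\|. \tag{S3}$$

**Green's function at the spectral radius** [18]. For a symmetric, irreducible, finite-range random walk on $\Gamma$, the Green's function at its radius of convergence decays exponentially, and its square has bounded sums over spheres. The walk with steps uniform on $\{\gamma:d(o,\gamma o)=1\}$ projects to simple random walk on $X$. With $\lambda=\|A\|$ and $G^0=\sum_{n\ge0}\lambda^{-n-1}A^n$, we obtain
$$G^0_{xy}\le Ce^{-c\,d(x,y)},\qquad\sum_{x\in B_R}(G^0_{ox})^2\le CR\quad(R\ge1). \tag{S4}$$

## S2. Comparison of columns of the Green's function

Loops allow paths to cancel. The following lemma shows that strong cancellation is unlikely, uniformly in $\eta$.

**Lemma S.1.** There is a constant $C_1$ such that $K=(2+1/W)^{C_1}$ is at least $e(q+1)$ and, for all sites $x,y$ and every deterministic $U\subset X$,

(i) $\mathbb E|G_{xy}|^{1/2}\le K$, also when sites are deleted;

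(ii) $\mathbb E|G_{xy}|^{-1/4}\le K^{d(x,y)+1}$;

(iii) $\mathbb E\big(\|1_Ug_y\|/\|1_Ug_x\|\big)^{1/8}\le K^{d(x,y)}$, with the convention $0/0=0$.

*Proof.* For any complex $a$, we have $\mathbb E|u_x-a|^{-1/2}\le\kappa:=\sqrt{8/W}$. Let $P$ be a polynomial that is affine in each of $m$ potentials, and in which their product has a coefficient of modulus one. Integrating one variable at a time gives
$$\mathbb E|P|^{-1/2}\le\kappa^m. \tag{S5}$$

Let $G_S$ be the block, on a finite set $S$, of the resolvent of any subgraph. By the Schur formula, each principal minor of $G_S$ is the reciprocal of such a polynomial. Expanding in principal minors gives $\mathbb E|\det(G_S+i)|^{1/2}\le(1+\kappa)^{|S|}$. Moreover,
$$(G_S+i)^*(G_S+i)=1+G_S^*G_S+2\operatorname{Im}G_S\ge1+G_S^*G_S .$$
Therefore
$$\mathbb E\det(1+G_S^*G_S)^{1/4}\le(1+\kappa)^{|S|}. \tag{S6}$$
Taking $S=\{x,y\}$ proves (i).

For (ii), choose a shortest path from $x$ to $y$. Let $\Lambda$ consist of the path and all its neighbors, and let $S$ be the outer boundary of $\Lambda$. Both sets have at most $C(d(x,y)+1)$ sites. Then
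$$M:=(G_\Lambda)^{-1}=H_\Lambda-z-A_{\Lambda S}\,G^{(\Lambda)}_S A_{S\Lambda}, \tag{S7}$$
where $G^{(\Lambda)}$ is the resolvent with $\Lambda$ deleted. The singular values obey $s_j(M)\le C+q^2s_j(G_S^{(\Lambda)})$. Hence Eq. (S6) gives
$$\mathbb E|\det M|^{1/2}\le C^{|\Lambda|}(1+\kappa)^{|S|}.$$

By Cramer's rule, $G_{xy}=P/\det M$, where $P$ is a cofactor. Regard $P$ as a polynomial in the potentials of $\Lambda$ off the path. It is affine in each of them. Up to sign, the coefficient of their product is the corner cofactor of $M$ restricted to the path.

The last term of Eq. (S7) vanishes on the path, and a shortest path has no chords. The restricted matrix is thus tridiagonal with off-diagonal entries $-1$, and its corner cofactor is $\pm1$. Equation (S5) and the Cauchy–Schwarz inequality prove (ii).

For (iii), assume $x\ne y$ and condition on all potentials except $u_y$. We may assume $1_U\varphi_y\ne0$. Projecting the last identity in Eq. (S1) onto this vector gives
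$$\frac{\|1_Ug_x\|}{\|1_Ug_y\|}\ge|\ell|,\qquad\ell=a(u_y-\Sigma_y)+\varphi_y(x),$$
where $a$ does not depend on $u_y$. We have $G_{xy}=\ell G_{yy}-a$. If $a\ne0$, write $\ell=a(u_y-w)$ with $w$ independent of $u_y$. Then
$$\frac1{|\ell|}\le\frac{|G_{yy}|+|u_y-w|^{-1}}{|G_{xy}|}.$$
If $a=0$, the same holds without the term containing $w$. The numerator has a moment of order $1/4$ bounded by $2\sqrt\kappa$. Cauchy–Schwarz and (ii) give (iii) after increasing $C_1$. ∎

Since $|B_R|\le(q+1)^R$, Markov's inequality has the following consequence. For each fixed $U$, with probability at least $1-2e^{-R}$,
$$K^{-16R}\|1_Ug_o\|\le\|1_Ug_y\|\le K^{16R}\|1_Ug_o\|\quad\text{for all }y\in B_R. \tag{S8}$$

From now on, $\alpha$ denotes an exponent of the form $c/\ln K$.

## S3. Concentration and branching of a column

For a function $F$ of the potential, let $F_\gamma(u)=F(u\circ\gamma)$. The use of rapid decay to control such translates also appears in Ref. [11].

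**Lemma S.2.** Let $0\le F\le1$ have mean $m>0$. Let $S\subset\Gamma$ be nonempty with $So\subset B_R$, where $R\ge1$. Then
$$\mathbb P(F_\gamma<m/2\text{ for all }\gamma\in S)\le\frac{CR^{2k}}{m|S|}.$$

*Proof.* Nonconstant finite products of normalized Legendre polynomials in the potentials form an orthonormal basis of the mean-zero functions. The group $\Gamma$ permutes this basis with finite stabilizers. Its action on mean-zero functions therefore embeds in a direct sum of regular representations. Rapid decay gives
$$\operatorname{Var}\Big(|S|^{-1}\sum_{\gamma\in S}F_\gamma\Big)\le CR^{2k}|S|^{-1}\operatorname{Var}F .$$
Now use $\operatorname{Var}F\le m$ and Chebyshev's inequality. ∎

**Lemma S.3.** For all $a>0$ and $T\ge1$,
$$\mathbb P(\|g_o\|\le a)\;\mathbb P(\|g_o\|>aT)\le CT^{-\alpha}.$$

*Proof.* Let $F$ be the indicator of $\|g_o\|\le a$, and assume its mean $m$ is positive. Take $S=\{\gamma:\gamma o\in B_R\}$, whose size grows exponentially in $R$. Except with probability $Ce^{-cR}/m$, some $y\in B_R$ has $\|g_y\|\le a$. Equation (S8) then gives
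$$\mathbb P(\|g_o\|>aK^{16R})\le Ce^{-cR}/m .$$
Choose $R=\lfloor\ln T/(16\ln K)\rfloor$. If $R=0$, the claim is trivial for $C$ large. ∎

**Lemma S.4.** For all $T\ge1$, $\ \mathbb P(\beta_o(g_o)<1/T)\le CT^{-\alpha}$.

*Proof.* Write $\mu_x(U)=\|1_Ug_x\|^2/\|g_x\|^2$. The geodesic rays extending the edges at a site divide the plane into $q\ge3$ closed sectors. Let $U$ be one of the sectors at $o$. By rotation symmetry, $F=\mu_o(U)$ has mean at least $1/q$. Its translates are $F_\gamma=\mu_{\gamma o}(\gamma U)$.

Fix one of the half-planes $\Pi_i$. If a site $y\in\Pi_i$ is sufficiently far from its boundary, the complement of $\Pi_i$ subtends an angle less than $2\pi/q$ at $y$. It then meets at most two sectors at $y$, so some sector at $y$ lies in $\Pi_i$. The sites with this property include all sites of a smaller half-plane. Consequently,
$$S=\{\gamma:\ \gamma o\in B_R,\ \gamma U\subset\Pi_i\}$$
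has at least $ce^{cR}$ elements once $R\ge C$.

By Lemma S.2, except with probability $Ce^{-cR}$, some $y\in B_R$ has $\mu_y(\Pi_i)\ge1/(2q)$. Applying Eq. (S8) to the sets $\Pi_i$ and $X$ yields
$$\mathbb P\big(\mu_o(\Pi_i)<K^{-64R}/(2q)\big)\le Ce^{-cR}.$$
For bounded $R$ this holds by increasing $C$.

By the choice of $D$, we have $\beta_o(g_o)\ge\mu_o(\Pi_1)\mu_o(\Pi_2)\mu_o(\Pi_3)$. Take the largest integer $R\ge0$ with $(2q)^3K^{192R}\le T$. If there is none, the claim is trivial. ∎

## S4. The bound at nonmetallic points

The next lemma is the main estimate. It shows that vanishing of the order parameter along any sequence forces quantitative localization at the limit point.

**Lemma S.5.** Suppose that $W_n\to W>0$ and $z_n\to E\in\mathbb R$, with $\theta(W_n,z_n)\to0$ and $\rho(W_n,z_n)\ge\rho_0>0$. Then at the parameters $(W,E+i\eta)$, for every $0<\eta\le1$ and $T\ge1$,
$$\mathbb P(\|g_o\|>T)+\mathbb P(Z>T)\le C(W\rho_0)^{-2}T^{-\alpha}.$$

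*Proof. Step 1: change of root.* Let $f,h$ be nonzero vectors. Their normalizations differ in norm by at most $2\|f-h\|/\|h\|$. The associated probability distributions then differ by at most the same amount in total variation. Hence $|\beta_o(f)-\beta_o(h)|\le6\|f-h\|/\|h\|$. Since also $\|h\|^2-\|f\|^2\le2\|h\|\|f-h\|$, we obtain
$$\|h\|^2\beta_o(h)\le\|f\|^2\beta_o(f)+8\|h\|\,\|f-h\|.$$

Take $f=g_x$ and $h=\varphi_o(x)g_o$, so that $f-h=G^{(o)}\delta_x$. Multiplying by $\eta$ and using the Ward identity gives
$$|\varphi_o(x)|^2\beta_o(g_o)\operatorname{Im}G_{oo}\le\beta_o(g_x)\operatorname{Im}G_{xx}+8|\varphi_o(x)|\big(\operatorname{Im}G^{(o)}_{xx}\operatorname{Im}G_{oo}\big)^{1/2}. \tag{S9}$$
This is trivially true if $\varphi_o(x)=0$. By mass transport and Eq. (1),
$$\sum_x\mathbb E[\beta_o(g_x)\operatorname{Im}G_{xx}]=\mathbb E\Big[\operatorname{Im}G_{oo}\sum_x\beta_x(g_o)\Big]\le C_0\pi\rho .$$

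Define
$$Z_R=\sum_{x\in B_R}|\varphi_o(x)|^2,\qquad Y_R=\sum_{x\in B_R}|\varphi_o(x)|\big(\operatorname{Im}G^{(o)}_{xx}\big)^{1/2}.$$
Sum Eq. (S9) over $x\in B_R$ and take the expectation on the event $Y_R\le\theta^{-1/2}$. The result is
$$\mathbb E_{\mathbb Q}\big[Z_R\,\beta_o(g_o);\ Y_R\le\theta^{-1/2}\big]\le C_0+\frac{8\theta^{1/2}}{\pi\rho}. \tag{S10}$$

*Step 2: a bound independent of $R$.* Fix $R$, work at $(W_n,z_n)$, and put $\delta=W\rho_0\le1$. The variables $Z_R$, $Y_R$, and $\beta_o(g_o)=\beta_o(\varphi_o)$ do not involve $u_o$. For events determined by them and for large $n$, Eq. (S2) gives $\mathbb Q\le2\mathbb P/\delta$.

Fix $\alpha$ so that Lemmas S.3 and S.4 hold at $W$ and at $W_n$ for all large $n$. Set $T_1=(8C/\delta)^{1/\alpha}$, with $C\ge1$ from Lemma S.4. For large $n$ we have three estimates.

- Lemma S.4 gives $\mathbb Q(\beta_o(g_o)<1/T_1)\le1/4$.
- Lemma S.1(i) shows that $Y_R$ is tight as $n\to\infty$. Since $\theta\to0$, we get $\mathbb Q(Y_R>\theta^{-1/2})\le1/8$.
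- The right side of Eq. (S10) is at most $2C_0$, so $\mathbb Q(Z_R\beta_o(g_o)>16C_0,\ Y_R\le\theta^{-1/2})\le1/8$.

Together they give $\mathbb Q(Z_R\le16C_0T_1)\ge1/2$. Thus, for every $R$ and all $n\ge n_0(R)$,
$$\mathbb P\big(Z_R(W_n,z_n)\le16C_0T_1\big)\ge\delta/4. \tag{S11}$$

*Step 3: passage to the limit point.* Let $f$ be the restriction of $\varphi_o(W_n,z_n)$ to $X\setminus\{o\}$. It solves $(H_n^{(o)}-z_n)f=b_o$, where $H_n$ has disorder $W_n$. Let $\chi(x)=(R-d(o,x))_+/(R-1)$, which equals one on the neighbors of $o$. The commutator $[A,\chi]f$ involves only values of $f$ in $B_R$. For $H$ at disorder $W$, we therefore have
$$(H^{(o)}-E)\chi f=b_o+e,\qquad\|e\|\le\Big(\frac q{R-1}+|z_n-E|+|W_n-W|\Big)Z_R^{1/2}.$$

Given $\eta$, choose first $R$ and then $n\ge n_0(R)$ so that the bracket is at most $\eta$. At $z=E+i\eta$ we have $\|G^{(o)}(H^{(o)}-E)\|\le1$ and $\|G^{(o)}\|\le1/\eta$. It follows that $\|G^{(o)}b_o\|\le2Z_R^{1/2}$, so $Z(W,E+i\eta)\le5Z_R(W_n,z_n)$. Equation (S11) yields
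$$\mathbb P\big(Z(W,E+i\eta)\le80C_0T_1\big)\ge\delta/4 .$$

*Step 4: the tail.* Given the other potentials, $|G_{oo}|\le4/W$ with probability at least $1/2$. Since $\|g_o\|^2=|G_{oo}|^2Z$, we obtain
$$\mathbb P(\|g_o\|\le a)\ge\delta/8,\qquad a=4W^{-1}(80C_0T_1)^{1/2}.$$
Here $a^\alpha\le C\delta^{-1/2}$, because $W^{-\alpha}\le C$. Lemma S.3 now gives $\mathbb P(\|g_o\|>T)\le C\delta^{-3/2}T^{-\alpha}$. For $T<a$ this follows from the same expression $8C\delta^{-1}(a/T)^\alpha$, which then exceeds one.

Finally, $Z>T$ requires $\|g_o\|>T^{1/4}$ or $|G_{oo}|<T^{-1/4}$. By Lemma S.1(ii), the second event has probability at most
$$\min\{1,KT^{-1/16}\}\le eT^{-1/(16\ln K)}.$$
Decreasing the constant in $\alpha$ completes the proof. ∎

## S5. Lower bound on the density of states

Euclidean versions of the next bound are due to Wegner and to Hislop and Müller [19]. We give a proof that does not require boundaries to be small compared with volumes.

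**Lemma S.6.** On each compact subset of $\Omega$, the function $\rho(W,E+i\eta)$ has a positive lower bound that is uniform in $0<\eta\le1$.

*Proof.* For $\eta$ bounded away from zero, use $\operatorname{Im}G_{oo}\ge\eta/(\|H\|+|z|)^2$. By compactness, it remains to treat $(W,z)$ near one point $(W_0,E_0)\in\Omega$.

Write $E_0=E_1+w$ with $E_1\in\sigma(-A)$ and $|w|<W_0/2$. Choose $\delta>0$ with $|w|+3\delta<W_0/2$, and put $\varepsilon=\delta/24$. Take a finitely supported unit vector $f$ with $\|(A+E_1)f\|\le\varepsilon$. Let $\Lambda$ consist of its support and all neighboring sites.

Suppose that $|z-E_0|\le\varepsilon$ and that $|u_x-w|\le\varepsilon$ on $\Lambda$. The matrix $M=(G_\Lambda)^{-1}$ has the form (S7), whose last term annihilates $f$. Whatever the potential outside $\Lambda$, we therefore have $\|Mf\|\le3\varepsilon$ and $\operatorname{Im}M\le-\eta$.

The function $h(\zeta)=\langle f,(M-\zeta)^{-1}f\rangle$ is the Borel transform of the probability measure $m(ds)=\pi^{-1}\operatorname{Im}h(s)\,ds$. The resolvent identity gives $|h(iy)-i/y|\le3\varepsilon/y^2$. At $y=\delta/2$,
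$$\frac34\le y\operatorname{Im}h(iy)=\int\frac{y^2\,m(ds)}{s^2+y^2}\le m([-\delta,\delta])+\frac14 .$$
Consequently,
$$\int_{-\delta}^{\delta}\operatorname{tr}\operatorname{Im}(M-s)^{-1}\,ds\ge\frac\pi2 .$$

Replacing $M$ by $M-s$ lowers every potential in $\Lambda$ by $s$. For $W$ near $W_0$, the shifted potentials remain in $[-W/2,W/2]$. Integrating over the cube $|u_x-w|\le\varepsilon$ and averaging over the exterior gives
$$2\delta\,W^{|\Lambda|}\,|\Lambda|\,\pi\rho(W,z)\ge\frac\pi2(2\varepsilon)^{|\Lambda|}.\qquad∎$$

## S6. Proof of Theorem 1

*Part (a).* Apply Lemma S.6 to a compact neighborhood of $\mathcal K$ in $\Omega$, obtaining $\rho_0>0$. Every point of $\mathcal I\cap\mathcal K$ then satisfies the hypotheses of Lemma S.5. Since $W$ is bounded away from zero on $\mathcal K$, this gives the tail bound with uniform constants. By Eq. (S2),
$$I\ge\frac1T\Big(1-\frac{\mathbb P(Z>T)}{W\rho_0}\Big).$$
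For one large $T$ depending only on $\mathcal K$ and the lattice, the right side is at least $1/(2T)$.

*Part (b).* Let $(W,E)$ be metallic, and suppose that $Z(E)<\infty$ with positive probability. As in Step 4 above, there are $a,m>0$ with $\mathbb P(\|g_o\|\le a)\ge m$ for all $\eta\le1$. Lemma S.3 shows that $\|g_o\|$ is tight, so $\operatorname{Im}G_{oo}=\eta\|g_o\|^2\to0$ in probability. Since $\mathbb E\operatorname{Im}G_{oo}\le\pi/W$, it follows that $\theta\to0$, a contradiction.

Thus $Z(E)=\infty$ almost surely. Equation (S2), Lemma S.6, and dominated convergence give $I\le\mathbb E[1/Z]/(W\rho)\to0$.

*Part (c), metallic energies.* The spectral-averaging arguments for purity and simplicity below follow standard lines [14,20].

At a metallic energy, $\theta$ is bounded below as $\eta\downarrow0$. By the Paley–Zygmund inequality, $(\operatorname{Im}G_{oo})^{1/2}=\eta^{1/2}\|g_o\|$ exceeds a fixed positive number with probability bounded below. Lemma S.3 then shows that $\mathbb P(\operatorname{Im}G_{oo}\le\varepsilon)\to0$ as $\varepsilon\to0$, uniformly in small $\eta$.

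Almost surely, therefore, $G_{oo}(E+i0)$ is finite with positive imaginary part for almost every metallic $E$. So $\nu'>0$ almost everywhere on the metallic energies. The singular part of $\nu$ is carried by energies at which $\Sigma_o(E+i0)$ is real. The metallic energies with this property form a Lebesgue-null set that does not depend on $u_o$. By spectral averaging, $\nu$ almost surely gives it no weight.

*Part (c), remaining energies.* Lemma S.5 gives $Z(E)<\infty$ almost surely at each point of $\mathcal I$. By spectral averaging, the part of $\nu$ outside the metallic energies is carried by $\{E:Z(E)<\infty\}$.

At such an energy, $|\Sigma_o'(E+i\eta)|\le Z(E)$. Hence a real limit $\Sigma_o(E)$ exists, and $|\Sigma_o(E+i\eta)-\Sigma_o(E)|\le\eta Z(E)$. If $u_o\ne\Sigma_o(E)$, then $\operatorname{Im}G_{oo}\to0$, and such energies have zero $\nu$-measure. If $u_o=\Sigma_o(E)$, then
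$$1/Z(E)\le\eta|G_{oo}|\le1/Z(E+i\eta),$$
so $E$ is an atom of weight $1/Z(E)$. The same reasoning applies at every site, which proves the claims about spectral type.

Suppose an eigenvalue were degenerate, and choose a site $x$ whose spectral measure charges it. Some eigenvector vanishes at $x$, so the eigenvalue is also an eigenvalue of $H^{(x)}$. The eigenvalues of $H^{(x)}$ form a countable set that does not depend on $u_x$. Spectral averaging excludes this almost surely.

Now let $J$ be a set of insulating energies on which Lemma S.5 applies with the constant $\rho_0$, and on which the DOS is at least $\rho_0$ almost everywhere. Then $\mathbb E\nu(J)\ge\rho_0|J|$. Apply mass transport to
$$m(x,y)=\mathbb E\sum_{E_n\in J}|\psi_n(x)|^2|\psi_n(y)|^2\,1\{|\psi_n(y)|^2<1/T\}.$$
Since $|\psi_n(o)|^2=1/Z(E_n)$ whenever $\psi_n(o)\ne0$, we obtain
$$\sum_ym(o,y)=\mathbb E\,\nu(\{E\in J:Z(E)>T\})\le\frac1W\int_J\mathbb P(Z(E)>T)\,dE .$$
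Lemma S.5 therefore gives
$$\Big\langle\sum_{x:\,|\psi(x)|^2<1/T}|\psi(x)|^2\Big\rangle_J\le C(W\rho_0)^{-3}T^{-\alpha}. \tag{S12}$$
This is the first bound in Eq. (3). Choosing $T$ so that the right side is at most $1/2$ gives $\langle\mathrm{IPR}\rangle_J\ge1/(2T)$. ∎

## S7. Proof of Theorem 2

For large $W$, the strong-disorder bound shows that $\|g_o\|$ is tight as $\eta\downarrow0$ at every energy. Then $\theta\to0$, so no energy is metallic.

For small $W$, we show that eigenfunctions near the band edge would have to occupy more sites than Eq. (S12) allows.

*Step 1: spectral weight near the edge.* Let $J_0=[-\lambda-W/2,\,-\lambda+3W/2]$ and $a=q+\lambda=\|q+A\|$. The operator $q+W/2-H$ dominates $q+A$ entrywise, and its spectrum lies in $[0,a+W]$. Spectral energies outside $J_0$ correspond to values below $a-W$. We apply Eq. (S3) to $(q+A)^n$, as in the return-probability bound of Ref. [18]:
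$$cn^{-2k}a^{2n}\le\big[(q+A)^{2n}\big]_{oo}\le\nu(J_0)(a+W)^{2n}+(a-W)^{2n}.$$

Choose $n=\lceil(k+1)aW^{-1}\ln(1/W)\rceil$. For small $W$,
$$cn^{-2k}\ge2W^{2k+1},\qquad(1-W/a)^{2n}\le W^{2k+2},\qquad(1+W/a)^{2n}\le2W^{-2k-2}.$$
Hence $\nu(J_0)\ge W^{4k+3}/2$.

The measure $\mathbb E\nu$ has density $\rho(W,E+i0)$, and $|J_0|=2W$. So this density exists and exceeds $\rho_0=W^{4k+3}$ on a set $J_1\subset J_0$ of positive measure. Removing finitely many points, we may assume $\{W\}\times J_1\subset\Omega$.

*Step 2: the energy cost of a small support.* Let $S$ contain at most $T$ sites, where $T\ge2$. Split $G^0$ into the parts with $d(x,y)\le R$ and $d(x,y)>R$. With $R$ a large multiple of $\ln T$, Eqs. (S3) and (S4) give
$$\|1_SG^01_S\|\le CR^{k+1/2}+CTe^{-cR}\le C(\ln T)^{k+1}.$$
This matrix dominates $\sum_n\lambda^{-n-1}(1_SA1_S)^n$ entrywise on $S$. Testing on a nonnegative top eigenvector of $1_SA1_S$ gives $\lambda-\|1_SA1_S\|\ge c(\ln T)^{-k-1}$. Thus every $f$ supported on at most $T$ sites satisfies
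$$\langle f,(\lambda-A)f\rangle\ge c(\ln T)^{-k-1}\|f\|^2. \tag{S13}$$

*Step 3: contradiction.* Set $T=\exp[\ln^3(1/W)]$. A normalized eigenfunction $\psi$ with energy in $J_0$ satisfies $\langle\psi,(\lambda-A)\psi\rangle\le2W$. Write $\psi=f+h$, where $h$ is the restriction of $\psi$ to the sites with $|\psi(x)|^2<1/T$. Then $f$ is supported on at most $T$ sites.

If $\|h\|^2\le W$, the bounds $0\le\lambda-A\le2q$ give
$$\langle f,(\lambda-A)f\rangle\le(4+4q)W,\qquad\|f\|^2\ge1-W .$$
For small $W$, this contradicts Eq. (S13). Every eigenfunction with energy in $J_0$ therefore has $\|h\|^2>W$.

Suppose that $J=\{E\in J_1:(W,E)\in\mathcal I\}$ has positive measure. For $E\in J$, Theorem 1(a) gives $\theta(W,E+i/n)\to0$. Lemma S.5 thus applies along this sequence with $\rho_0=W^{4k+3}$. Equation (S12), with $\alpha\ge c/\ln(1/W)$, yields
$$W\le\big\langle\|h\|^2\big\rangle_J\le CW^{-12k-12}\exp[-c\ln^2(1/W)].$$
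This fails for all sufficiently small $W$. Hence almost every energy in $J_1$ is metallic. Because $\mathcal M$ is open, the metallic energies at this disorder contain an interval. ∎
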